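\documentclass[12pt]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\allowdisplaybreaks
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\one}{\mathbf{1}}

\title[Fatou's theorem for Siegel domains]{Fatou's theorem for Poisson--Szeg\H{o} integrals\\ on arbitrary Siegel domains}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}

\begin{abstract}
In this paper, we study the boundary behavior of Poisson--Szeg\H{o} integrals on a Siegel domain over an arbitrary regular convex cone. We prove that the integrals of finite measures and of $L^p$-functions, $1\leq p\leq\infty$, have restricted admissible limits almost everywhere, and that the maximal operator is of weak type $(1,1)$. This extends to all Siegel domains a theorem of E.~M.~Stein and N.~J.~Weiss on symmetric domains. The same holds along all geometrically decreasing heights, which may be tangent to the boundary of the cone. Finally, we construct tube domains on which convergence fails for merely decreasing heights and for two-parameter families of heights.
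\end{abstract}
\maketitle

\section{Introduction}
By Fatou's theorem, the Poisson integral of an integrable function on the real line tends to that function nontangentially almost everywhere. In several complex variables the role of the upper half-plane is played by the Siegel domains. They include the tube domains over convex cones and, up to biholomorphism, all bounded homogeneous domains. We formulate the problem for these domains as follows.

Let $\Omega\subset\R^n$ be a regular cone, that is, a nonempty open convex cone containing no straight line. Let $Q:\C^m\times\C^m\to\C^n$ be a Hermitian map, linear in the first variable, with $Q(v,v)\in\overline\Omega\setminus\{0\}$ for $v\neq0$. We allow $m=0$. The associated Siegel domain is
\begin{equation*}
\D=\{(z,v)\in\C^n\times\C^m;\ \Im z-Q(v,v)\in\Omega\}.
\end{equation*}
Its Shilov boundary is identified with a nilpotent group $N$ of affine automorphisms of $\D$. Every point of $\D$ is uniquely written as $\zeta=g(iy,0)$ with $g\in N$ and $y\in\Omega$, and we call $y$ the {\it height} of $\zeta$. If $S$ is the Szeg\H{o} kernel of $\D$, the Poisson--Szeg\H{o} kernel and the Poisson--Szeg\H{o} integral of a finite complex Borel measure $\mu$ on $N$ are
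\begin{equation*}
P(\zeta,h)=\frac{|S(\zeta,h)|^2}{S(\zeta,\zeta)},\qquad P\mu(\zeta)=\int_NP(\zeta,h)\,d\mu(h)
\end{equation*}
(see \cite{gindikin,koranyi}). For $f\in L^p(N)$ we define $Pf$ by the same formula with $d\mu=f\,dh$.

Each $y\in\Omega$ determines a homogeneous norm $\|\cdot\|_y$ on $N$, which we define in Section \ref{sec:review}. For a set $E\subset\Omega$ and $\alpha>0$, we put
\begin{gather*}
\Gamma_{E,\alpha}(g)=\{ga(iy,0);\ y\in E,\ a\in N,\ \|a\|_y\leq\alpha\},\\
M_{E,\alpha}\mu(g)=\sup\{|P\mu(\zeta)|;\ \zeta\in\Gamma_{E,\alpha}(g)\}\quad(g\in N).
\end{gather*}
\begin{definition}
Suppose that $0\in\overline E$. A function $F$ on $\D$ has the {\it admissible limit $c$ along $E$} at $g\in N$ if, for every $\alpha>0$, we have $F(\zeta)\to c$ as the height of $\zeta\in\Gamma_{E,\alpha}(g)$ tends to $0$. We call $E$ {\it restricted} if it is a cone with $\overline E\setminus\{0\}\subset\Omega$.
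\end{definition}
For restricted $E$ this is the classical restricted admissible convergence. We are concerned with two questions.
\begin{enumerate}
\item[(Q1)] If $f\in L^p(N)$ and $E$ is restricted, does $Pf$ have the admissible limit $f$ along $E$ almost everywhere?
\item[(Q2)] What remains true when the heights are not restricted?
\end{enumerate}
The following two answers to (Q1) date from the 1960s.
\begin{theorem}[Kor\'anyi and Stein, \cite{KS}]
The answer to \textup{(Q1)} is affirmative for every Siegel domain when $p=\infty$.
\end{theorem}
\begin{theorem}[N. Weiss, \cite{weiss1,weiss2}; Stein and N. Weiss, \cite{SW}]
The answer to \textup{(Q1)} is affirmative for $1\leq p\leq\infty$ when $\D$ is symmetric.
\end{theorem}
The second theorem became part of the theory of Poisson integrals on symmetric spaces developed by Stein \cite{stein} and Sj\"ogren \cite{sjogren}. Outside the symmetric case, Dickson obtained almost everywhere convergence for tubes over polytopic and ``rounded'' cones \cite{dickson1}, and for polytopic Siegel domains \cite{dickson2}. For homogeneous Siegel domains and $1<p\leq\infty$, Damek, Hulanicki and Penney \cite{DHP} proved the stronger semirestricted convergence, in which the height depends on several independent parameters.

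These results for $p<\infty$ rely on a transitive group or on a special shape of the cone. As far as we know, (Q1) has remained open for a general cone for every $p<\infty$, and the case $p=1$ was not known for all homogeneous domains. We give a complete answer.
\begin{theorem}[see Corollary \ref{cor:restricted}]\label{intro:restricted}
Let $\D$ be any Siegel domain, and let $E$ be restricted. Then $M_{E,\alpha}$ is of weak type $(1,1)$ and is bounded on $L^p(N)$ for $1<p\leq\infty$. If $f\in L^p(N)$ with $1\leq p\leq\infty$, then $Pf$ has the admissible limit $f$ along $E$ almost everywhere. If $\mu$ is a finite measure, then the admissible limit of $P\mu$ along $E$ exists almost everywhere and equals the density of the absolutely continuous part of $\mu$.
\end{theorem}

We turn to (Q2). Some condition on $E$ is needed, since convergence along $E=\Omega$ fails already for symmetric domains \cite{SW}. We write $y\leq y'$ when $y'-y\in\overline\Omega$.
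\begin{definition}\label{def:geometric}
Let $A\geq1$ and $0<\vartheta<1$. A set $E\subset\Omega$ is {\it $(A,\vartheta)$-geometric} if there is a sequence $(y_k)_{k\in\Z}$ in $\Omega$ such that
\begin{equation*}
y_{k+1}\leq\vartheta y_k\quad(k\in\Z),\qquad E\subset\bigcup_{k\in\Z}\{y;\ A^{-1}y_k\leq y\leq Ay_k\}.
\end{equation*}
\end{definition}
Restricted sets are geometric. So are the curves $\sum_it^{a_i}e_i$ $(t>0)$ in $\Omega$ with $a_i>0$ and $e_i\in\overline\Omega$, which can be tangent to $\partial\Omega$.
\begin{theorem}[see Theorems \ref{thm:maximal} and \ref{thm:fatou}]\label{intro:geometric}
Theorem \ref{intro:restricted} holds for every $(A,\vartheta)$-geometric set $E$ with $0\in\overline E$. The weak type constant of $M_{E,\alpha}$ is bounded in terms of $n,m,A,\vartheta,\alpha$ alone, independently of $\Omega$ and $Q$.
\end{theorem}
Our last theorem shows that one cannot take $\vartheta=1$, and that the semirestricted theory does not extend to general cones, even for bounded functions.
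\begin{theorem}[see Theorems \ref{thm:monotone} and \ref{thm:two}]\label{intro:counter}
\textup{(i)} For every $1\leq p<\infty$ there are a tube domain, a sequence of heights $y_1\geq y_2\geq\cdots$ tending to $0$, and $f\in L^p$ such that $\limsup_kPf(x+iy_k)=\infty$ for all $x$ in a cube.

\textup{(ii)} There are a regular cone $\Omega\subset\R^4$, vectors $e_1,e_2\in\overline\Omega$ with $e_1+e_2\in\Omega$, and a compact set $K\subset\R^4$ of positive measure such that
\begin{equation*}
\liminf_{t_1,t_2\to+0}P1_K(x+i(t_1e_1+t_2e_2))=0\quad(x\in K).
\end{equation*}
\end{theorem}

For a general cone the kernel has no closed form, and our proof of Theorem \ref{intro:geometric} uses no pointwise decay estimate. We control the mass of its tail by the fact that it reproduces bounded holomorphic exponentials. We control its $L^1$ modulus of continuity by an inner product of two Szeg\H{o} kernels. Since $S(\zeta,h)$ is holomorphic in $\zeta$, the supremum over an approach region is dominated by a supremum over a sequence of averaged kernels. To these we apply a Calder\'on--Zygmund argument in the manner of Zo \cite{zo}.

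The paper is organized as follows. In Section \ref{sec:review}, we recall the Szeg\H{o} kernel and introduce the norms $\|\cdot\|_y$. In Section \ref{sec:estimates}, we prove the three kernel estimates just described. Section \ref{sec:maximal} contains the proofs of Theorems \ref{intro:restricted} and \ref{intro:geometric}. In Section \ref{sec:examples}, we construct the domains of Theorem \ref{intro:counter}.

\section{Siegel domains and their Poisson--Szeg\H{o} kernels}\label{sec:review}
Throughout the paper we put $q=n+m$. We write $|F|$ for the Lebesgue measure of a set $F$, and $\|\mu\|$ for the total variation of a measure $\mu$. The open dual cone of $\Omega$ is denoted by $\Omega^*$, and the pairing $\langle\cdot,\cdot\rangle$ on $\R^n$ is extended bilinearly to $\C^n$.

\subsection{The group $N$ and its norms}
The group $N$ is $\R^n\times\C^m$ with the product and the action
\begin{gather*}
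(x,v)(x',v')=(x+x'+2\Im Q(v,v'),\,v+v'),\\
(x,v)(z,w)=(z+x+2iQ(w,v)+iQ(v,v),\,w+v)\quad((z,w)\in\D).
\end{gather*}
The action is complex affine, has Jacobian $1$, and preserves heights. Lebesgue measure on $N$ is invariant under both translations and under the inversion $(x,v)\mapsto(-x,-v)$. For $g=(x,v)$, we put $z(g)=x+iQ(v,v)$, so that $g(iy,0)=(z(g)+iy,v)$.

For $y\in\Omega$, the set $\Sigma_y=\{\eta\in\overline{\Omega^*};\langle\eta,y\rangle=1\}$ is compact and spans $\R^n$. We define
\begin{gather*}
|z|_y=\max_{\eta\in\Sigma_y}|\langle\eta,z\rangle|\quad(z\in\C^n),\qquad\|g\|_y=|z(g)|_y^{1/2}\quad(g\in N),\\
B_y(r)=\{g\in N;\ \|g\|_y\leq r\}\quad(r>0).
\end{gather*}
Thus $|\cdot|_y$ is a norm on $\C^n$, and for $x\in\R^n$ we have $|x|_y\leq t$ if and only if $-ty\leq x\leq ty$. The sets $B_y(r)$ form a base of compact neighborhoods of the identity. On the Heisenberg group $\|\cdot\|_y$ is the Kor\'anyi norm, and assertion (i) below is due to Cygan \cite{cygan} in that case.

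\begin{lemma}\label{lem:norm}
Let $y,y'\in\Omega$, $z\in\C^n$, and $g,g'\in N$.
\begin{enumerate}
\item[\textup{(i)}] $\|g^{-1}\|_y=\|g\|_y$ and $\|gg'\|_y\leq\|g\|_y+\|g'\|_y$.
\item[\textup{(ii)}] If $y'\leq ty$, then $|z|_y\leq t|z|_{y'}$ and $\|g\|_y\leq t^{1/2}\|g\|_{y'}$.
\item[\textup{(iii)}] $|B_y(r)|=r^{2q}|B_y(1)|$.
\item[\textup{(iv)}] There are $\eta_1,\dots,\eta_n\in\Sigma_y$, independent of $z$, such that $|z|_y\leq\sum_j|\langle\eta_j,z\rangle|$.
\end{enumerate}
\end{lemma}
\begin{proof}
Write $g=(x,v)$ and $g'=(x',v')$. Then $z(g^{-1})=-\overline{z(g)}$ and $z(gg')=z(g)+z(g')+2iQ(v',v)$. For $\eta\in\Sigma_y$, the Cauchy--Schwarz inequality gives
\begin{equation*}
|\langle\eta,Q(v',v)\rangle|^2\leq\langle\eta,Q(v,v)\rangle\langle\eta,Q(v',v')\rangle\leq\|g\|_y^2\|g'\|_y^2.
\end{equation*}
This proves (i). Assertion (ii) holds because $|z|_y$ is the supremum of $|\langle\eta,z\rangle|/\langle\eta,y\rangle$ over $\eta\in\Omega^*$. The dilation $(x,v)\mapsto(r^2x,rv)$ gives (iii). For (iv), choose $\eta_1,\dots,\eta_n\in\Sigma_y$ maximizing $|\det(\eta_1,\dots,\eta_n)|$. By Cramer's rule, every element of $\Sigma_y$ is of the form $\sum_jc_j\eta_j$ with $|c_j|\leq1$.
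\end{proof}

\begin{example}\label{ex:geometric}
(i) Let $E$ be restricted, and fix $e\in\Omega$. By compactness there is $A_0\geq 1$ such that $A_0^{-1}|y|e\leq y\leq A_0|y|e$ for all $y\in E$, where $|y|$ is the Euclidean norm. Hence $E$ is $(2A_0,1/2)$-geometric, with $y_k=2^{-k}e$. Moreover, $\|(x,v)\|_y^2$ is comparable to $(|x|+|v|^2)/|y|$ for $y\in E$. Up to a change of aperture, the sets $\Gamma_{E,\alpha}(g)$ are therefore the classical restricted admissible regions.

(ii) Let $e_1,\dots,e_r\in\overline\Omega$ have their sum in $\Omega$, and let $a_1,\dots,a_r>0$. The curve $y(t)=\sum_it^{a_i}e_i$ $(t>0)$ is geometric, with $y_k=y(2^{-k})$, $\vartheta=2^{-\min a_i}$ and $A=2^{\max a_i}$.
\end{example}

\subsection{The Szeg\H{o} kernel}
For $\xi\in\Omega^*$, let $Q_\xi$ be the positive definite Hermitian form $\langle\xi,Q(\cdot,\cdot)\rangle$ on $\C^m$. We set $\det Q_\xi=1$ when $m=0$. Define
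\begin{equation*}
L(w)=c\int_{\Omega^*}e^{-\langle\xi,w\rangle}\det Q_\xi\,d\xi\quad(w\in\Omega+i\R^n),\qquad c=(2\pi)^{-n}(2/\pi)^m.
\end{equation*}
The function $L$ is holomorphic and homogeneous of degree $-q$. On $\Omega$ it is positive and decreasing for the order $\leq$. The Szeg\H{o} kernel \cite{gindikin} is
\begin{equation*}
S((z,v),(z',v'))=L(-i(z-\overline{z'})-2Q(v,v')),
\end{equation*}
where $h=(x,v)\in N$ is identified with the boundary point $(z(h),v)$. In particular, $S(\zeta,h)$ is holomorphic in $\zeta\in\D$. Put
\begin{equation*}
S_y(x,v)=L(y+Q(v,v)+ix),\qquad P_y=|S_y|^2/L(2y).
\end{equation*}
Substitution in the formula for $S$ gives
\begin{equation}\label{eq:invariance}
S(g(iy,0),h)=S_y(g^{-1}h),\qquad P(g(iy,0),h)=P_y(g^{-1}h).
\end{equation}
The function $P_y$ is bounded and continuous, and $P_y(h^{-1})=P_y(h)$. We need two instances of the reproducing property of $S$, and we include their short proofs.

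\begin{lemma}\label{lem:reproducing}
Let $y\in\Omega$, $\eta\in\overline{\Omega^*}$, and $b\in N$. Then
\begin{gather}
\int_Ne^{i\langle\eta,z(h)\rangle}P_y(h)\,dh=e^{-\langle\eta,y\rangle},\label{eq:exponential}\\
\int_NS_y(b^{-1}h)\overline{S_y(h)}\,dh=L(2y-iz(b)).\label{eq:inner}
\end{gather}
In particular, $P_y$ is a probability density.
\end{lemma}
\begin{proof}
Write $h=(x,v)$. Since $\Omega^*+\eta\subset\Omega^*$, Parseval's formula shows that $\int e^{i\langle\eta,z(h)\rangle}|S_y(h)|^2dx$ equals
\begin{equation*}
(2\pi)^nc^2\int_{\Omega^*}e^{-\langle2\xi+\eta,y\rangle}e^{-2Q_{\xi+\eta}(v,v)}\det Q_\xi\det Q_{\xi+\eta}\,d\xi.
\end{equation*}
The integral of $e^{-2Q_{\xi+\eta}(v,v)}$ over $\C^m$ is $(\pi/2)^m/\det Q_{\xi+\eta}$. Integration in $v$ therefore gives $e^{-\langle\eta,y\rangle}L(2y)$. The case $\eta=0$ shows that $S_y\in L^2(N)$, and \eqref{eq:exponential} follows.

Next let $b=(x_0,v_0)$. In the same way, $\int S_y(b^{-1}h)\overline{S_y(h)}\,dx$ equals
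\begin{equation*}
(2\pi)^nc^2\int_{\Omega^*}e^{-\langle\xi,2y-iz(b)\rangle}e^{-2Q_\xi(v,v)+2Q_\xi(v_0,v)}(\det Q_\xi)^2\,d\xi.
\end{equation*}
The integrand has modulus at most $e^{-2\langle\xi,y\rangle-Q_\xi(v,v)}(\det Q_\xi)^2$, so we may integrate first in $v$. The antiholomorphic factor $e^{2Q_\xi(v_0,v)}$ has mean $1$ on each circle $\{e^{it}v\}$, and we obtain \eqref{eq:inner}.
\end{proof}

\section{Integral estimates for the kernel}\label{sec:estimates}
\subsection{Tails and translations}
\begin{proposition}\label{prop:tail}
For $y\in\Omega$ and $R>0$, we have
\begin{equation*}
\int_{\|h\|_y>R}P_y(h)\,dh\leq\frac{2n^2}{R^2}.
\end{equation*}
\end{proposition}
\begin{proof}
Let $\eta\in\Sigma_y$, and put $Z(h)=\langle\eta,z(h)\rangle$. Then $\Im Z\geq0$, and \eqref{eq:exponential} gives $\int e^{itZ}P_y=e^{-t}$ for $t\geq0$. For $r>0$, we multiply this equality by $re^{-rt}$ and integrate in $t$. We get
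\begin{equation*}
\int_N\frac{ir}{Z+ir}P_y=\frac{r}{r+1},\quad\text{that is,}\quad\int_N\frac{Z}{Z+ir}P_y=\frac{1}{r+1}.
\end{equation*}
The function
\begin{equation*}
\Re\frac{Z}{Z+ir}=\frac{|Z|^2+r\Im Z}{|Z|^2+2r\Im Z+r^2}
\end{equation*}
is nonnegative, and it is at least $1/2$ where $|Z|\geq r$. Hence $\int_{|Z|\geq r}P_y\leq2/r$. If $\|h\|_y>R$, then $|\langle\eta_j,z(h)\rangle|\geq R^2/n$ for one of the $n$ vectors $\eta_j$ of Lemma \ref{lem:norm} (iv). Taking $r=R^2/n$ and summing over $j$ completes the proof.
\end{proof}

\begin{proposition}\label{prop:translation}
For $y\in\Omega$ and $b\in N$, we have
\begin{equation*}
\int_N|P_y(hb)-P_y(h)|\,dh\leq2\sqrt q\,\|b\|_y.
\end{equation*}
\end{proposition}
\begin{proof}
For $\xi\in\Omega^*$, the number $\langle\xi,z(b)\rangle$ has nonnegative imaginary part. Thus
\begin{equation*}
|e^{i\langle\xi,z(b)\rangle}-1|\leq|\langle\xi,z(b)\rangle|\leq\langle\xi,y\rangle\|b\|_y^2.
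\end{equation*}
Euler's identity for $L$ reads $c\int\langle\xi,2y\rangle e^{-\langle\xi,2y\rangle}\det Q_\xi\,d\xi=qL(2y)$. It follows that
\begin{equation*}
|L(2y-iz(b))-L(2y)|\leq\tfrac q2\|b\|_y^2L(2y).
\end{equation*}
Consider the unit vectors $u=S_y/L(2y)^{1/2}$ and $u_b=u(b^{-1}\,\cdot)$ of $L^2(N)$. By \eqref{eq:inner} and the last inequality, $\|u_b-u\|_2^2\leq q\|b\|_y^2$. Hence
\begin{equation*}
\int_N|P_y(b^{-1}h)-P_y(h)|\,dh\leq2\|u_b-u\|_2\leq2\sqrt q\,\|b\|_y.
\end{equation*}
It remains to replace $h$ by $h^{-1}$ and to use $P_y(h^{-1})=P_y(h)$.
\end{proof}

\subsection{Averaged kernels}
For $y\in\Omega$ and $A\geq1$, we consider the compact subset
\begin{equation*}
W_y(A)=\{a(iy',0);\ A^{-1}y\leq y'\leq Ay,\ \|a\|_y\leq A\}
\end{equation*}
of $\D$. The next proposition serves as a substitute for Harnack's inequality on this set.

\begin{proposition}\label{prop:average}
Let $A\geq1$, and let $\Phi_y(h)$ be the mean of $P(\zeta,h)$ over $\zeta\in W_y(2A)$ with respect to Lebesgue measure. Then $\Phi_y$ is a probability density on $N$, and there is a constant $C_0=C_0(n,m,A)$ such that
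\begin{align}
&P(\zeta,h)\leq C_0\Phi_y(h)&&(\zeta\in W_y(A),\ h\in N),\label{eq:majorant}\\
&\int_{\|h\|_y>R}\Phi_y(h)\,dh\leq C_0R^{-2}&&(R>0),\label{eq:tail}\\
&\int_N|\Phi_y(hb)-\Phi_y(h)|\,dh\leq C_0\|b\|_y&&(b\in N).\label{eq:smooth}
\end{align}
\end{proposition}
\begin{proof}
By \eqref{eq:invariance}, $\Phi_y$ is a mean of the probability densities $P_{y'}(a^{-1}\,\cdot)$ with $(2A)^{-1}y\leq y'\leq2Ay$ and $\|a\|_y\leq2A$. For these $y'$, the norms $\|\cdot\|_y$ and $\|\cdot\|_{y'}$ differ by a factor of at most $(2A)^{1/2}$. So \eqref{eq:smooth} follows from Proposition \ref{prop:translation}. If $\|h\|_y>R\geq4A$, then $\|a^{-1}h\|_{y'}>(8A)^{-1/2}R$. Proposition \ref{prop:tail} now gives \eqref{eq:tail} for $R\geq4A$. For $R<4A$ it holds as soon as $C_0\geq16A^2$.

To prove \eqref{eq:majorant}, we use the bounded balanced open set
\begin{equation*}
O_y=\{(z,v)\in\C^q;\ |z|_y<1/4,\ |Q(v,v)|_y<1/4\}.
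\end{equation*}
Let $\zeta=a(iy',0)\in W_y(A)$. For $(z,v)\in O_{y'}$, we have $(iy'+z,v)=b(iy'',0)$ with $b=(\Re z,v)$ and $y''=y'+\Im z-Q(v,v)$. Here $y'/2\leq y''\leq2y'$ and $\|b\|_{y'}\leq1$, whence $\|ab\|_y\leq A+A^{1/2}\leq2A$. Therefore
\begin{equation*}
a((iy',0)+O_{y'})\subset W_y(2A).
\end{equation*}
The left side is balanced about $\zeta$ and has volume $|O_{y'}|$. Since $S(\cdot,h)$ is holomorphic, the mean value inequality yields
\begin{equation*}
|S(\zeta,h)|^2\leq\frac1{|O_{y'}|}\int_{W_y(2A)}|S(\zeta',h)|^2\,d\zeta'.
\end{equation*}
A point $(z,v)\in W_y(2A)$ satisfies $|z|_y\leq6A^2$ and $|Q(v,v)|_y\leq4A^2$. Thus $W_y(2A)\subset25A^2O_y\subset25A^3O_{y'}$, and $|W_y(2A)|\leq(25A^3)^{2q}|O_{y'}|$. Finally, every $\zeta'\in W_y(2A)$ has height at least $y'/(2A^2)$, so that $S(\zeta',\zeta')\leq(2A^2)^qS(\zeta,\zeta)$. These inequalities together give \eqref{eq:majorant}.
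\end{proof}

\section{Maximal inequalities and admissible limits}\label{sec:maximal}
In this section $(y_k)_{k\in\Z}$ is a sequence in $\Omega$ with $y_{k+1}\leq\vartheta y_k$. We abbreviate $\|\cdot\|_{y_k}$, $B_{y_k}$, $\Phi_{y_k}$ to $\|\cdot\|_k$, $B_k$, $\Phi_k$. By Lemma \ref{lem:norm} (ii),
\begin{equation}\label{eq:nested}
\|g\|_k\leq\vartheta^{(l-k)/2}\|g\|_l\quad(k\leq l).
\end{equation}
For a finite positive measure $\mu$ on $N$, we put
\begin{equation*}
T_k\mu(g)=\int_N\Phi_k(g^{-1}h)\,d\mu(h).
\end{equation*}

\subsection{The weak type inequality}
The ratios $|B_{k-1}(1)|/|B_k(1)|$ need not be bounded, so the usual Calder\'on--Zygmund decomposition is not available. We combine Zo's method \cite{zo} with the reduction to point masses of de Guzm\'an \cite{guzman}. We spread the masses by a device taken from Tolsa's decomposition for nondoubling measures \cite{tolsa}.

\begin{proposition}\label{prop:weak}
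For every finite positive measure $\mu$ and every $\lambda>0$,
\begin{equation*}
\Bigl|\Bigl\{\sup_kT_k\mu>5\lambda\Bigr\}\Bigr|\leq\Bigl(5^{2q}+\frac{2C_0}{1-\vartheta^{1/2}}\Bigr)\frac{\|\mu\|}\lambda.
\end{equation*}
\end{proposition}
\begin{proof}
By \eqref{eq:nested}, $|B_k(1)|\to\infty$ as $k\to-\infty$. Hence it is enough to estimate the maximum over $k_0\leq k\leq k_1$, where $k_0<k_1$ and $\|\mu\|\leq\lambda|B_{k_0}(1)|$.

We may also assume that $\mu$ is a finite sum of point masses. Indeed, given $\varepsilon>0$, divide a compact set carrying all but $\varepsilon$ of the mass into finitely many Borel sets $X_i\subset h_iB_{k_1}(\varepsilon)$, and put $\mu_\varepsilon=\sum_i\mu(X_i)\delta_{h_i}$. By \eqref{eq:smooth}, we have $\|T_k\mu-T_k\mu_\varepsilon\|_{L^1}\leq\varepsilon+C_0\varepsilon\|\mu\|$ for $k\leq k_1$, so the inequality passes from $\mu_\varepsilon$ to $\mu$.

Thus let $\mu=\sum_ic_i\delta_{h_i}$ with $c_i>0$. Let $\kappa_i$ be the least $k\in(k_0,k_1]$ such that $\mu(h_iB_k(2))>\lambda|B_k(1)|$. If there is no such $k$, put $\kappa_i=k_1+1$. In both cases, the set $D_i=h_iB_{\kappa_i-1}(1)$ satisfies
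\begin{equation}\label{eq:parent}
\mu(h_iB_{\kappa_i-1}(2))\leq\lambda|D_i|.
\end{equation}

First we estimate the exceptional set $G=\bigcup_{\kappa_i\leq k_1}h_iB_{\kappa_i}(1)$. Go through the sets $h_iB_{\kappa_i}(2)$ with $\kappa_i\leq k_1$ in order of increasing $\kappa_i$, and select each one that is disjoint from those already selected. Every set $h_jB_{\kappa_j}(2)$ of this family meets a selected one with $\kappa_i\leq\kappa_j$, and then $h_jB_{\kappa_j}(1)\subset h_iB_{\kappa_i}(5)$. Summing over the selected indices, we obtain
\begin{equation}\label{eq:exceptional}
|G|\leq5^{2q}\sum|B_{\kappa_i}(1)|\leq5^{2q}\|\mu\|/\lambda.
\end{equation}

Next we construct functions $\varphi_i\geq0$, vanishing outside $D_i$, such that
\begin{equation}\label{eq:spread}
\int_N\varphi_i=c_i,\qquad\sum_i\varphi_i\leq4\lambda.
\end{equation}
Number the atoms so that $\kappa_1\geq\kappa_2\geq\cdots$. Suppose that $\varphi_j$ has been constructed for $j<i$, and that $\psi=\sum_{j<i}\varphi_j\leq4\lambda$. If $j<i$ and $D_j$ meets $D_i$, then $h_j\in h_iB_{\kappa_i-1}(2)$. So \eqref{eq:parent} gives both $\int_{D_i}\psi\leq\lambda|D_i|$ and $c_i\leq\lambda|D_i|$. The set $F_i=\{h\in D_i;\psi(h)\leq2\lambda\}$ therefore has measure at least $|D_i|/2$. The function $\varphi_i=c_i|F_i|^{-1}1_{F_i}$ is at most $2\lambda$, and $\psi+\varphi_i\leq4\lambda$. This proves \eqref{eq:spread}.

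In $T_k\mu$ we now replace $c_i\delta_{h_i}$ by $\varphi_i\,dh$ whenever $k<\kappa_i$. Since $\int\Phi_k=1$, it follows from \eqref{eq:spread} that $T_k\mu\leq4\lambda+H_1+H_2$ for $k_0\leq k\leq k_1$, where
\begin{align*}
H_1(g)&=\sum_i\sum_{\kappa_i\leq k\leq k_1}c_i\Phi_k(g^{-1}h_i),\\
H_2(g)&=\sum_i\sum_{k_0\leq k<\kappa_i}\int_N|\Phi_k(g^{-1}h_i)-\Phi_k(g^{-1}h)|\varphi_i(h)\,dh.
\end{align*}
If $g\notin G$ and $\kappa_i\leq k\leq k_1$, then $\|g^{-1}h_i\|_k>\vartheta^{-(k-\kappa_i)/2}$ by \eqref{eq:nested}. Thus \eqref{eq:tail} gives
\begin{equation*}
\int_{N\setminus G}H_1\leq C_0\sum_ic_i\sum_{k\geq\kappa_i}\vartheta^{k-\kappa_i}=\frac{C_0\|\mu\|}{1-\vartheta}.
\end{equation*}
If $h\in D_i$ and $k<\kappa_i$, then $h=h_ib$ with $\|b\|_k\leq\vartheta^{(\kappa_i-1-k)/2}$. Thus \eqref{eq:smooth} gives
\begin{equation*}
\int_NH_2\leq C_0\sum_ic_i\sum_{k<\kappa_i}\vartheta^{(\kappa_i-1-k)/2}=\frac{C_0\|\mu\|}{1-\vartheta^{1/2}}.
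\end{equation*}
The result follows from \eqref{eq:exceptional} and Chebyshev's inequality for $H_1+H_2$ on $N\setminus G$.
\end{proof}

\begin{theorem}\label{thm:maximal}
Let $E$ be $(A,\vartheta)$-geometric, and let $\alpha>0$. There is a constant $C=C(n,m,A,\vartheta,\alpha)$ such that
\begin{equation*}
|\{M_{E,\alpha}\mu>\lambda\}|\leq C\|\mu\|/\lambda
\end{equation*}
for all finite complex measures $\mu$ and all $\lambda>0$. Moreover, $M_{E,\alpha}$ is bounded on $L^p(N)$ for $1<p\leq\infty$.
\end{theorem}
\begin{proof}
The function $M_{E,\alpha}\mu$ is measurable, being a supremum of continuous functions. Let $(y_k)$ be as in Definition \ref{def:geometric}, and apply Proposition \ref{prop:average} with $A'=\max(A,\alpha A^{1/2})$ in place of $A$. If $A^{-1}y_k\leq y\leq Ay_k$ and $\|a\|_y\leq\alpha$, then $a(iy,0)\in W_{y_k}(A')$. By \eqref{eq:invariance} and \eqref{eq:majorant}, we then have
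\begin{equation}\label{eq:domination}
|P\mu(ga(iy,0))|\leq C_0T_k|\mu|(g).
\end{equation}
Proposition \ref{prop:weak} gives the first assertion. Since $M_{E,\alpha}f\leq\|f\|_\infty$, the second follows from the Marcinkiewicz interpolation theorem.
\end{proof}

\subsection{Almost everywhere convergence}
\begin{theorem}\label{thm:fatou}
Let $E$ be a geometric set with $0\in\overline E$.
\begin{enumerate}
\item[\textup{(i)}] Let $\mu=f\,dh+\mu_s$ be the Lebesgue decomposition of a finite complex measure on $N$. Then $P\mu$ has the admissible limit $f(g)$ along $E$ at almost every $g\in N$.
\item[\textup{(ii)}] If $f\in L^p(N)$ with $1\leq p\leq\infty$, then $Pf$ has the admissible limit $f(g)$ along $E$ at almost every $g\in N$.
\end{enumerate}
\end{theorem}
\begin{proof}
It suffices to treat each integer $\alpha>0$ separately. All limits below are taken as the height $y$ of $\zeta\in\Gamma_{E,\alpha}(g)$ tends to $0$. For any $\varepsilon>0$ we eventually have $y\leq\varepsilon y_0$, and then $B_y(\alpha+R)\subset B_0(\varepsilon^{1/2}(\alpha+R))$. By Proposition \ref{prop:tail}, the mass of $P(\zeta,\cdot)$ outside $gB_y(\alpha+R)$ is at most $2n^2R^{-2}$. Consequently
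\begin{equation}\label{eq:continuous}
P\varphi(\zeta)\to\varphi(g)\quad\text{if $\varphi$ is bounded and is continuous at $g$}.
\end{equation}

Next let $\sigma$ be a finite measure carried by a compact null set $K$. If $\delta>0$, $g\notin KB_0(\delta)$ and $h\in K$, then $\|g^{-1}h\|_k>\delta\vartheta^{-k/2}$ for $k\geq0$. By \eqref{eq:tail},
\begin{equation*}
\int_{N\setminus KB_0(\delta)}\sum_{k\geq0}T_k|\sigma|\leq C_0\|\sigma\|\delta^{-2}\sum_{k\geq0}\vartheta^k<\infty.
\end{equation*}
Letting $\delta\to0$, we see that $T_k|\sigma|\to0$ almost everywhere as $k\to\infty$. The index $k$ in \eqref{eq:domination} tends to $\infty$ as $y\to0$, because $y_k\leq Ay$. Hence $P\sigma(\zeta)\to0$ for almost every $g$.

Now we prove (i). Given $\varepsilon>0$, we can write $\mu=\varphi\,dh+\sigma+\nu$, where $\varphi\in C_c(N)$, the measure $\sigma$ is as above, and $\|f-\varphi\|_{L^1}\leq\|\nu\|<\varepsilon$. For almost every $g$, we then have
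\begin{equation*}
\limsup|P\mu(\zeta)-f(g)|\leq M_{E,\alpha}\nu(g)+|f(g)-\varphi(g)|.
\end{equation*}
By Theorem \ref{thm:maximal}, the right side exceeds $2\lambda$ on a set of measure at most $(C+1)\varepsilon/\lambda$. Letting $\varepsilon\to0$ and then $\lambda\to0$, we obtain (i).

For (ii), fix $r>0$ and write $f=f_1+f_2$, where $f_1\in L^1(N)$ and $f_2$ is a bounded function vanishing on $B_0(r)$. Applying (i) to $f_1$ and \eqref{eq:continuous} to $f_2$, we get the assertion almost everywhere in the interior of $B_0(r)$. Since $r$ is arbitrary, the proof is complete.
\end{proof}

Example \ref{ex:geometric} (i) now gives the answer to (Q1).
\begin{corollary}\label{cor:restricted}
On every Siegel domain, the conclusions of Theorems \ref{thm:maximal} and \ref{thm:fatou} hold for every restricted set $E$.
\end{corollary}

\section{Divergence on certain tube domains}\label{sec:examples}
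In this section $m=0$. Thus $N=\R^n$, $\D=\R^n+i\Omega$, $\|x\|_y=|x|_y^{1/2}$, and
\begin{equation}\label{eq:scaling}
Pf(x_0+i\varepsilon y)=\int_{\R^n}f(x_0+\varepsilon x)P_y(x)\,dx\quad(\varepsilon>0).
\end{equation}
Each of the two cones below takes different shapes at widely separated scales.

\subsection{Decreasing sequences of heights}
\begin{theorem}\label{thm:monotone}
Let $1\leq p<\infty$, let $d>2p$ be an integer, and let $n=d+2$. There are a regular cone $\Omega\subset\R^n$, a sequence $y_1\geq y_2\geq\cdots$ in $\Omega$ tending to $0$, and a nonnegative $f\in L^p(\R^n)$ such that
\begin{equation*}
\limsup_{k\to\infty}Pf(x+iy_k)=\infty\quad(x\in[-1,1]^n).
\end{equation*}
\end{theorem}
\begin{proof}
Let $(\theta_j)_{j\geq1}$ be a sequence of rational points of $[1,2]^d$ in which every such point occurs infinitely often, and put $\lambda_j=j!$. We define $\Omega$ through its dual cone
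\begin{equation*}
\Omega^*=\{(\xi,\sigma,\beta)\in(0,\infty)^d\times\R\times(0,\infty);\ |\sigma|<\lambda_l\langle\xi,\theta_l\rangle+\beta/\lambda_l\ \ (l\geq1)\}.
\end{equation*}
Near any point with $\xi\in(0,\infty)^d$, all but finitely many of these inequalities hold automatically. So $\Omega^*$ is open, and it is clearly convex and contains no line. Put $\one=(1,\dots,1)\in\R^d$, $\tau_j=\sqrt j/\lambda_j^2$, and $w_j=(\one,0,\tau_j)$. Then $w_j\in\Omega$ and $w_{j+1}\leq w_j$.

First we compute limits of the kernels $P_{w_j}$. Write $x=(u,s,t)\in\R^d\times\R\times\R$, and consider the rescaled density
\begin{equation*}
\widetilde P_j(u,s,t)=(\tau_j/\lambda_j)P_{w_j}(u,s/\lambda_j,\tau_jt).
\end{equation*}
A change of variables in the definition of $L$ shows that $\widetilde P_j$ is the Poisson--Szeg\H{o} kernel at the height $(\one,0,1)$ for the dual cone
\begin{equation*}
\Omega_j^*=\Bigl\{(\xi,\sigma,\beta);\ \xi\in(0,\infty)^d,\ \beta>0,\ |\sigma|<\frac{\lambda_l}{\lambda_j}\langle\xi,\theta_l\rangle+\frac{\lambda_j\beta}{\lambda_l\sqrt j}\ \ (l\geq1)\Bigr\}.
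\end{equation*}
The bound on $|\sigma|$ is at least $\sqrt j\,\beta$ for $l<j$, and at least $j\langle\xi,\one\rangle$ for $l>j$. For $l=j$ it equals $\langle\xi,\theta_j\rangle+\beta/\sqrt j$, which is at most $2\langle\xi,\one\rangle+\beta$.

Let $j\to\infty$ with $\theta_j=\theta$ fixed. By dominated convergence, $\widetilde P_j$ tends uniformly to the kernel $P^\theta$ for the dual cone given by $\xi\in(0,\infty)^d$, $\beta>0$ and $|\sigma|<\langle\xi,\theta\rangle$. Integrating first in $\sigma$, we find
\begin{equation*}
P^\theta(u,s,t)=\frac{c(\theta)}{s^2(1+t^2)}\Bigl|\prod_{r=1}^d\frac1{1+i(u-s\theta)_r}-\prod_{r=1}^d\frac1{1+i(u+s\theta)_r}\Bigr|^2,
\end{equation*}
where $c(\theta)$ is positive and continuous on $[1,2]^d$. Suppose that
\begin{equation}\label{eq:tube}
s\geq2,\qquad|u-s\theta|_\infty\leq1,\qquad|t|\leq1.
\end{equation}
Then the first product has modulus at least $2^{-d/2}$, and the second has modulus at most $3^{-d}$. Hence there is $c_d>0$ with the following property. For every $R\geq4$ and every rational $\theta\in[1,2]^d$, there are arbitrarily large $j$ such that $\widetilde P_j\geq c_dR^{-2}$ at all points satisfying \eqref{eq:tube} and $s\leq2R$.

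Now let $R$ run through $4,8,16,\dots$. Take a finite set of rational points $\theta$ that is $(4R)^{-1}$-dense in $[1,2]^d$ for the norm $|\cdot|_\infty$. Choose one index $j$ as above for each of these points, and let $J_R$ be the set of chosen indices. We arrange that $\max J_R<\min J_{2R}$. Put
\begin{equation*}
\Lambda_R=R\Z^d+[-\tfrac12,\tfrac12]^d.
\end{equation*}
Given $u_0\in\R^d$, there is $z\in R\Z^d$ with $z-u_0\in[R,2R]^d$, and there is a point $\theta$ in our finite set with $|z-u_0-R\theta|_\infty\leq1/4$. The box
\begin{equation*}
|u_0+u-z|_\infty\leq\tfrac12,\qquad R\leq s\leq R+\tfrac18,\qquad|t|\leq1
\end{equation*}
has volume $1/4$, and its points satisfy \eqref{eq:tube}. For the corresponding $j\in J_R$, we obtain
\begin{equation}\label{eq:hit}
\int_{|x|_\infty\leq3R}1_{\Lambda_R}(u_0+u)P_{w_j}(x)\,dx\geq\tfrac14c_dR^{-2}.
\end{equation}

Fix $\gamma$ with $2<\gamma<d/p$, and define
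\begin{equation*}
f_R(x)=R^\gamma1_{\Lambda_R}(R^2u)1_{[-2,2]^n}(x),\qquad f=\sum_Rf_R.
\end{equation*}
Then $\|f_R\|_p^p=4^nR^{\gamma p-d}$, so $f\in L^p(\R^n)$. By \eqref{eq:scaling} and \eqref{eq:hit}, for each $x\in[-1,1]^n$ and each $R$ there is $j\in J_R$ such that
\begin{equation*}
Pf(x+iR^{-2}w_j)\geq\tfrac14c_dR^{\gamma-2}.
\end{equation*}
The points $R^{-2}w_j$ $(j\in J_R)$, listed in order of increasing $j$, form the required sequence.
\end{proof}

\subsection{Two-parameter families of heights}
We use the following theorem, which also appears in the discussion of unrestricted convergence in \cite{SW}.
\begin{theorem}[Nikodym, \cite{nikodym}; see also \cite{guzman}]\label{thm:nikodym}
There is a measurable set $\mathcal N\subset[0,1]^2$ of measure $1$ such that through every point $u\in\mathcal N$ there passes a line meeting $\mathcal N$ only at $u$.
\end{theorem}

Choose norms $p_1,p_2,\dots$ on $\R^2$ such that every norm $p$ on $\R^2$ satisfies $p\leq p_j\leq2p$ for some $j$. Then choose positive numbers $\lambda_j$ increasing so fast that
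\begin{equation}\label{eq:fast}
p_l\leq\frac12\Bigl(\frac{\lambda_j}{\lambda_l}+\frac{\lambda_l}{\lambda_j}\Bigr)p_j,\qquad p_j(u)\leq\frac{\lambda_j}j|u|\quad(j,l\geq1,\ u\in\R^2).
\end{equation}
We consider the cone
\begin{equation*}
\Omega=\{(a,b,u)\in\R\times\R\times\R^2;\ a,b>0,\ p_j(u)<a/\lambda_j+\lambda_jb\ \ (j\geq1)\}.
\end{equation*}
It is open by the second inequality in \eqref{eq:fast}, and it is convex and contains no line. Put $e_1=(1,0,0)$, $e_2=(0,1,0)$ and
\begin{equation*}
E=\{t_1e_1+t_2e_2;\ t_1,t_2>0\}\subset\Omega.
\end{equation*}
For $y\in\Omega$, let $\nu_y$ be the image of the measure $P_y(x)\,dx$ under $(a,b,u)\mapsto u$.

\begin{lemma}\label{lem:marginal}
For every norm $p$ on $\R^2$ there is $y\in E$ such that
\begin{equation*}
\nu_y(\{p>R\})\leq32/R,\qquad|\nu_y(X+u)-\nu_y(X)|\leq6\,p(u)^{1/2}
\end{equation*}
for all $R>0$, all $u\in\R^2$, and all Borel sets $X\subset\R^2$.
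\end{lemma}
\begin{proof}
Take $j$ with $p\leq p_j\leq2p$, and put $y=\frac12(\lambda_je_1+\lambda_j^{-1}e_2)$. Let $x=(a,b,u)$. If $ty\pm x\in\overline\Omega$, then $p_j(u)\leq t\pm(a/\lambda_j+\lambda_jb)$. Thus $p(u)\leq p_j(u)\leq|x|_y$, and the first inequality follows from Proposition \ref{prop:tail} with $n=4$.

Conversely, if $p_j(u)\leq t$, then $ty\pm(0,0,u)\in\overline\Omega$ by the first inequality in \eqref{eq:fast}. Hence $|(0,0,u)|_y\leq2p(u)$, and the second inequality follows from Proposition \ref{prop:translation}.
\end{proof}

\begin{lemma}\label{lem:avoid}
Let $F\subset\mathcal N\cap(0,1)^2$ be compact, and let $\varepsilon>0$. There is a finite set $Y\subset E$ such that
\begin{equation*}
\min_{y\in Y}\nu_y(F+\Z^2-u_0)<\varepsilon\quad(u_0\in F+\Z^2).
\end{equation*}
\end{lemma}
\begin{proof}
The function $u_0\mapsto\nu_y(F+\Z^2-u_0)$ is continuous and periodic. By compactness, it is enough to find one suitable $y\in E$ for a given $u_0\in F$.

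Put $X=F+\Z^2-u_0$. We use orthonormal coordinates $(u_1,u_2)$ in which the line of Theorem \ref{thm:nikodym} through $u_0$ is parallel to the first axis. There is $r>0$ such that $X$ coincides with $F-u_0$ in the disc $|u|\leq r$. Let $M$ be a positive integer, and put $\delta=rM^{-4}$. The compact set $\{u\in X;|u|\leq r,|u_1|\geq\delta\}$ does not meet the first axis. Hence, for sufficiently large $\kappa\geq1$, the norm
\begin{equation*}
p(u)=(M/r)(|u_1|+\kappa|u_2|)
\end{equation*}
exceeds $M$ on this set. It also exceeds $M$ for $|u|>r$. Therefore
\begin{equation*}
X\subset\{p>M\}\cup T,\qquad T=\{u;\ |u_1|<\delta\}.
\end{equation*}
Let $y$ be given by Lemma \ref{lem:marginal} for this norm. The strips $T+(2l\delta,0)$ with $0\leq l<M$ are disjoint, so one of them has $\nu_y$-measure at most $1/M$. Since $p(2l\delta,0)\leq2M^{-2}$, it follows that $\nu_y(T)\leq10/M$. Thus $\nu_y(X)\leq42/M$, which is less than $\varepsilon$ for large $M$.
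\end{proof}

\begin{theorem}\label{thm:two}
For the cone $\Omega\subset\R^4$ defined above, there is a compact set $K\subset\R^4$ with $|K|\geq1/2$ such that
\begin{equation*}
\liminf_{E\ni y\to0}P1_K(x+iy)=0\quad(x\in K).
\end{equation*}
\end{theorem}
\begin{proof}
For $l\geq1$, choose a compact set $F_l\subset\mathcal N\cap(0,1)^2$ with $|F_l|>1-3^{-l}$. Let $Y_l$ be the finite set given by Lemma \ref{lem:avoid} for $F_l$ and $\varepsilon=1/l$. Take a positive integer $m_l$ such that $|y|/m_l<1/l$ for all $y\in Y_l$. We put
\begin{equation*}
F=[0,1]^2\cap\bigcap_{l\geq1}m_l^{-1}(F_l+\Z^2),\qquad K=[0,1]^2\times F.
\end{equation*}
Then $K$ is compact, and $|K|\geq1-\sum_l3^{-l}=1/2$. Let $x=(a,b,u_0)\in K$. For each $l$ we have $m_lu_0\in F_l+\Z^2$. By \eqref{eq:scaling}, some $y\in Y_l$ therefore satisfies
\begin{equation*}
P1_K(x+iy/m_l)\leq\nu_y(F_l+\Z^2-m_lu_0)<1/l.
\end{equation*}
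Since $y/m_l\in E$ and $|y|/m_l<1/l$, the theorem follows.
\end{proof}

\end{document}
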